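\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EV}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth dependence of SRB measures near circle extensions]{Smooth dependence of SRB measures on open sets of partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
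Let $f(b,y)=(Ab,y+\varphi(b))$ be a circle extension of a hyperbolic automorphism of $\T^2$, or of a linear expanding map of $\T$, where $\varphi$ is not cohomologous to a constant. We prove that every map $C^3$ close to $f$ has a unique SRB measure, which mixes exponentially with uniform constants. Given $r\ge3$ and $r'<r-1$, this measure is a $C^{r'}$ function of the parameter along every $C^r$ family in a neighbourhood of $f$. The hypothesis on $\varphi$ is necessary, and for $r\geq 6$ the conclusion fails at $r'=r-1$.

For an expanding base, Z.~Zhang had obtained the range $r'\le r/2-9$. For a hyperbolic base we get open sets of diffeomorphisms of $\T^3$, not uniformly hyperbolic, on which response of any prescribed order holds at every point. Some of these sets consist of mostly contracting diffeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

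The statistics of a dissipative system are described by the invariant measures which are seen from a set of initial conditions of positive volume. We use the terminology of \cite{Zh}.

\begin{defi}
Let $g$ be a smooth self-map of a compact manifold. The basin of a probability measure $\mu$ is the set of points $p$ such that $\frac1n\sum_{i<n}\delta_{g^ip}$ converges weakly to $\mu$. We call $\mu$ an SRB measure if its basin has positive Lebesgue measure.
\end{defi}

Ruelle \cite{Ru} proved that the SRB measure of a hyperbolic attractor is differentiable with respect to the map. Much less is known in the presence of a center direction. Dolgopyat \cite{Do2} proved differentiability \emph{at} certain rapidly mixing diffeomorphisms with isometric center. A perturbation destroys the isometry, so this does not give differentiability at nearby maps. He also asked whether the dependence is smooth for mostly contracting diffeomorphisms \cite[Question 13.3]{Do1}. Zhang \cite{Zh} found a mostly contracting counterexample on $\T^3$, and pointed out that no non-trivial positive example was available.

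The positive result of \cite{Zh} concerns non-invertible maps. On a $C^r$ neighbourhood of a stably ergodic map $(b,y)\mapsto(\ell b,y+\varphi(b))$ of $\T^2$, the SRB measure is unique and depends on the map in a $C^{r'}$ way, provided $r\ge20$ and $r'\le r/2-9$. The spectral theory of such endomorphisms has since been developed by Castorrini and Liverani \cite{CL} and by Tsujii \cite{Ts2}. Response has also been proved for random circle extensions of expanding maps \cite{CN}, and within several classes of skew products \cite{AB,DH}.

For endomorphisms, the mechanism is the transversality of the unstable cones coming from different preimages, which can be checked in finite time. For diffeomorphisms it must be replaced by the joint non-integrability of two foliations which are only H\"older, and this is a condition on all small scales. Even for unperturbed circle extensions of Anosov maps of $\T^2$, where rapid mixing goes back to \cite{Do3}, exponential mixing was listed as open in \cite{Na}; see \cite{Le} for generic extensions. The closest work to ours is that of Tsujii and Zhang \cite{TZ2}. They prove exponential convergence to a unique SRB measure for all diffeomorphisms that are close, in a $C^k$ topology with $k$ large, to the time-one map of a generic volume-preserving three-dimensional Anosov flow. Their main theorems do not address the dependence of this measure on the map.

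In this paper we prove smooth dependence on a whole neighbourhood of every stably ergodic circle extension of a hyperbolic automorphism of $\T^2$. The perturbations need not preserve a volume, a smooth fibration or a smooth foliation. We know of no earlier open set of transitive non-Anosov diffeomorphisms on which linear response has been proved everywhere. The same proof applies to the endomorphisms of \cite{Zh}, and gives the optimal order of differentiability in both cases.

\section{Main results}

Let $\T=\R/\Z$. We treat two cases together:
\begin{itemize}
\item[(D)] $B=\T^2$, and $A\in GL(2,\Z)$ is hyperbolic;
\item[(E)] $B=\T$, and $A$ is the multiplication by an integer $\ell\ge2$.
\end{itemize}
Put $M=B\times\T$. Given $\varphi\in C^3(B,\R)$, define
\[
f:M\to M,\qquad f(b,y)=(Ab,\,y+\varphi(b)).
\]

\begin{defi}
We say that $f$ is \emph{non-integrable} if $\varphi$ is not of the form $\psi\circ A-\psi+c$ with $\psi$ continuous and $c\in\R$. A \emph{$C^r$ family} in a set $\cU$ of maps is a $C^r$ map $(t,p)\mapsto g_t(p)$ from $(-1,1)\times M$ to $M$ with $g_t\in\cU$ for all $t$. For non-integer $r'$, the notation $C^{r'}$ refers to the usual H\"older class.
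\end{defi}

\begin{thm}\label{thm:diff}
Let $f$ be non-integrable, in case {\rm(D)} or {\rm(E)}. Let $r\ge3$ be an integer and let $0<r'<r-1$. There is a $C^3$ open neighbourhood $\cU$ of $f$ with the following properties.
\begin{enumerate}
\item Every $g\in\cU$ has a unique SRB measure $\mu_g$.
\item For every $C^r$ family in $\cU$ and every $\phi\in C^{r-1}(M)$, the function $t\mapsto\int\phi\,d\mu_{g_t}$ is $C^{r'}$ on $(-1,1)$. Its norm on a compact interval $J$ is bounded in terms of $J$, $\norm\phi_{C^{r-1}}$ and the $C^r$ norm of the family on $J\times M$.
\item In case {\rm(E)}, $\mu_{g_t}$ has a density, which is jointly $C^{r'}$ in $(t,p)$.
\end{enumerate}
\end{thm}

If $\varphi=\psi\circ A-\psi+c$, we can make $c$ rational by adding a small constant to $\varphi$. The resulting map is not ergodic and has no SRB measure. So the hypothesis is necessary. This also shows that it holds for the stably ergodic maps of \cite{Zh}, and case (E) of Theorem \ref{thm:diff} therefore contains \cite[Theorem 1]{Zh}.

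Most of the work goes into the following statement. What matters for Theorem \ref{thm:diff} is that neither $C$ nor $\kappa$ depends on $g$. Recall that a u-Gibbs state is an invariant probability measure with absolutely continuous conditional measures on the strong unstable leaves.

\begin{thm}\label{thm:mix}
Let $f$ be non-integrable. There are $C,\kappa>0$ and a $C^3$ open neighbourhood of $f$ in which every $g$ has an invariant probability measure $\mu_g$ such that
\begin{equation}\label{eq:mix}
\Big|\int\psi\cdot\phi\circ g^n\,dm-\int\psi\,dm\int\phi\,d\mu_g\Big|\le Ce^{-\kappa n}\norm\psi_{C^1}\norm\phi_{C^1}
\end{equation}
for $m\in\{\Leb,\mu_g\}$, all $n\ge0$ and all $\psi,\phi\in C^1(M)$. The measure $\mu_g$ has full support, and its basin has full Lebesgue measure. In case {\rm(D)} it is the only u-Gibbs state of $g$.
\end{thm}

The range of $r'$ in Theorem \ref{thm:diff} cannot be enlarged.

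\begin{thm}\label{thm:sharp}
Let $r\ge6$, and let $f$ be non-integrable and $C^r$. In every $C^3$ neighbourhood of $f$ there is a $C^r$ family with $g_0=f$ such that, for some trigonometric polynomial $\phi$, the function $t\mapsto\int\phi\,d\mu_{g_t}$ is not $C^{r-1}$ on any neighbourhood of $0$.
\end{thm}

We also obtain the positive examples for Dolgopyat's question that were missing in \cite{Zh}. Here mostly contracting means that every u-Gibbs state has negative center exponent.

\begin{cor}\label{cor:mc}
In case {\rm(D)}, the set $\cU$ of Theorem \ref{thm:diff} contains a $C^3$ open set of topologically mixing, mostly contracting, non-Anosov diffeomorphisms which has $f$ in its closure.
\end{cor}

The proof of Theorem \ref{thm:mix} rests on the cancellation mechanism of Dolgopyat \cite{Do0}. The description of non-integrability by template functions is due to Tsujii \cite{Ts1}. The use of scales adapted to the non-integrability, and the fact that conditions on templates can survive perturbation, come from Tsujii and Zhang \cite{TZ1,TZ2}. We implement these ideas differently. We use the size of the holonomy itself as a distance, and prove a Lasota--Yorke inequality for the associated Sobolev norm by a variance argument. Theorem \ref{thm:diff} then follows by interpolation. In particular we never need one Banach space on which all the perturbed operators act.

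\subsection*{Further aspects}
1. The neighbourhood in Theorem \ref{thm:diff} depends on $r$ and $r'$. We do not claim $C^\infty$ dependence on a fixed neighbourhood.

2. Theorem \ref{thm:sharp} does not cover $r=3,4,5$. It concerns $C^r$ families as defined above; the families in \cite{Zh} are required to have additional mixed derivatives.

3. Section \ref{sec:gap} applies over any mixing Markov shift. We verify its hypothesis only in cases (D) and (E). Extensions of general Anosov diffeomorphisms are not treated.

\subsection*{Plan of the paper}
In Section \ref{sec:trans} we state a transversality property, reduce Theorem \ref{thm:mix} to two propositions, and prove that the property holds near $f$. In Section \ref{sec:gap} we show that it implies a uniform spectral gap. Theorem \ref{thm:diff} and Corollary \ref{cor:mc} are proved in Section \ref{sec:diff}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

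\section{Transversality property}\label{sec:trans}

In this section $g$ is $C^3$ close to $f$. Constants are uniform in $g$, and $\eps$ denotes a positive quantity which tends to $0$ as $g\to f$.

In case (D), let $(u,s)$ be linear coordinates on the cover of $B$, with coordinate vectors $e_u,e_s$, in which $A=\mathrm{diag}(\lambda,\lambda')$, $|\lambda|>1$, $|\lambda\lambda'|=1$. In case (E) there is only the coordinate $u$, and $\lambda=\ell$. Put $\Lambda=|\lambda|$.

\subsection{Markov partitions}

We use the following standard facts from the theory of normally hyperbolic foliations, see \cite{HPS,PSW}.
\begin{itemize}
\item There is a map $\Pi:M\to B$, $\eps$-close to the projection, with $\Pi g=A\Pi$. Its fibers $\Gamma_b=\{(c_b(y),y):y\in\T\}$ are the center leaves. The maps $c_b$ are bounded in $C^2$, satisfy $|c_b'|\le\eps$, and depend H\"older continuously on $b$ in $C^0$, hence in $C^1$.
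\item Strong unstable leaves are graphs over the $u$-axis with bounded derivatives of orders $1,2,3$. The map $\Pi$ sends them homeomorphically onto lines parallel to $e_u$. In case (E) they depend on the choice of a backward orbit.
\item In case (D) the same holds for strong stable leaves. The bundles $E^u,E^s$ are $\eps$-close to those of $f$. They are uniformly $(1-\eta)$-H\"older, where we fix $\eta=1/100$; this holds because the three rates of $g$ are close to $\Lambda,1,\Lambda^{-1}$.
\end{itemize}
We parametrise each center leaf by $y$. The maps induced by $g$ between center leaves are then bounded in $C^2$, with derivative in $[e^{-\eps},e^\eps]$.

Fix a Markov partition for $A$, into small parallelograms in case (D) \cite{AW}, and into the intervals $[i/\ell,(i+1)/\ell]$ in case (E). Let $P$ be the primitive stochastic matrix which codes Lebesgue measure. Write a two-sided admissible sequence as $\xi=(x,w)$, with past $x=(\xi_i)_{i\le0}$ and future $w=(\xi_i)_{i\ge1}$. Let $\sigma$ be the shift, and let $\Gamma_\xi$ be the center leaf over the point coded by $\xi$.

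Denote by $X$ the space of pasts, and by $\nu$ the stationary Markov measure on $X$. Put
\[
[x]_n=\{x'\in X: x'_i=x_i\text{ for }-n\le i\le0\}.
\]
The distance between two pasts is $2^{-n}$, where $n\geq0$ is minimal with $x_{-n}\ne x'_{-n}$. If a finite word $w$ can follow $x$, then $xw\in X$ is the concatenation. Only admissible words are considered.

Sliding along strong unstable leaves defines a holonomy $\Gamma_{(x,w)}\to\Gamma_{(x,w')}$. If $x_0=x'_0$, there is likewise a stable holonomy $\Gamma_{(x,w)}\to\Gamma_{(x',w)}$; in case (E) these two leaves coincide and it is the identity. Holonomies commute with $g$.

For each symbol $a$ choose a symbol $a^+$ which can follow it, and a past $x^a$ ending in $a$. Let $w^a=a^+a^{++}\cdots$. For $\xi=(x,w)$ with $x_0=a$, let $\Phi_\xi:\T\to\Gamma_\xi$ be the composition of holonomies
\[
\T\simeq\Gamma_{(x^a,w^a)}\to\Gamma_{(x,w^a)}\to\Gamma_{(x,w)}.
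\]
In the coordinates $\Phi_\xi$ all unstable holonomies are the identity, and so are the stable holonomies along the futures $w^a$. Hence $\Phi_{\sigma\xi}^{-1}\,g\,\Phi_\xi$ depends only on the past $xw_1$ of $\sigma\xi$. We denote it by $G_{xw_1}$. For a word $w=w_1\cdots w_k$ and $x'\in[x]_0$, put
\begin{equation}\label{eq:defs}
\begin{gathered}
G^w_x=G_{xw}\circ\dots\circ G_{xw_1},\qquad T_w(x,y)=(xw,G_x^wy),\\
H^w_{x',x}=(G^w_{x})^{-1}\circ G^w_{x'}.
\end{gathered}
\end{equation}
We identify a finite word $w$ with the future $ww^a$, where $a$ is the last symbol of $xw$. Such futures are dense. Then $H^w_{x',x}$ is the stable holonomy from $\Gamma_{(x',w)}$ to $\Gamma_{(x,w)}$, read in the coordinates $\Phi$.

For $z=(x,y)$, the points $\Phi_{(x,w)}(y)$, with $w$ ranging over all futures, form a strong unstable arc $W(z)$ of length comparable to $1$. Let $\lambda_u$ be the derivative of $g$ along strong unstable leaves in the coordinate $u$. Let $m_z$ be the probability measure on $W(z)$ whose density $\varrho$ with respect to $du$ satisfies
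\[
\varrho(q)/\varrho(q')=\prod_{k\ge1}\lambda_u(g^{-k}q')/\lambda_u(g^{-k}q).
\]
The arc $gW(z)$ is the union of the non-overlapping arcs $W(T_az)$. Therefore
\begin{equation}\label{eq:push}
g_*m_z=\sum_a\pi_{xa}(y)\,m_{T_az},\qquad\text{with }\pi_{xa}(y)>0,\quad\sum_a\pi_{xa}(y)=1 .
\end{equation}

The holonomies, their derivatives, the arcs $W(z)$ and the densities $\varrho$ are all limits of finite-time approximations. The $k$-th approximation is exponentially accurate, uniformly in $g$. It is H\"older in all variables, with a fixed exponent and constant $C^k$, and it tends to its counterpart for $f$ as $g\to f$. It follows that these objects are uniformly H\"older, with a smaller exponent, and $\eps$-close to their counterparts for $f$. In particular, all holonomies have derivative in $[e^{-\eps},e^\eps]$.

\subsection{The property and its use}

\begin{defi}\label{def:chain}
A \emph{chain} consists of orientation preserving $C^1$ diffeomorphisms $G_x$ of $\T$ and positive functions $\pi_x$ on $\T$, for $x\in X$, with $\sum_a\pi_{xa}=1$. With the notation \eqref{eq:defs}, we set
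\begin{align*}
Qu(x,y)&=\sum_a\pi_{xa}(y)\,u(T_a(x,y)),\\
\omega_n(x,y)&=\sup\{|H^w_{x',x''}(y)-y| : x',x''\in[x]_n,\ w\text{ a finite word}\}.
\end{align*}
Let $K\ge2$, $\alpha\in(0,\frac12]$, $\theta=2^{-\alpha}$ and $n_0\geq1$. The chain is \emph{$(K,\alpha,n_0)$-transversal} if the following hold.
\begin{itemize}
\item[(C1)] $G_x(y)$ and $\log\pi_x(y)$ are $\alpha$-H\"older in $(x,y)$ with constant $K$. Also $\norm{H^w_{x',x}-\id}_{C^1}\le K\theta^n$ for all $w$, $n$ and $x'\in[x]_n$.
\item[(C2)] For each symbol $a$, the map $G_{xa^+}$ is the same for all $x$ with $x_0=a$.
\item[(C3)] For all $n\ge n_0$, all $j\ge0$ and all words $v$ of length $j$,
\[
\omega_n\ge K^{-n},\quad \omega_{n+1}\ge K^{-1}\omega_n,\quad\omega_{n+j}\le K\theta^j\omega_n,\quad\omega_{n+j}\circ T_v\le K\theta^j\omega_n .
\]
\end{itemize}
A chain is \emph{rigid} if $G_x(y)=y+\vartheta(x)$ and $\pi_{xa}=P(x_0,a)$. Another chain is \emph{$\eps$-close} to this one if $|G_x(y)-y-\vartheta(x)|$, $|\log G_x'|$ and $|\log(\pi_{xa}/P(x_0,a))|$ are at most $\eps$.
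\end{defi}

By the previous subsection, the chain of $g$ satisfies (C1) and (C2) with uniform constants. It is $\eps$-close to the chain of $f$, which is rigid. Theorem \ref{thm:mix} splits into the next two statements.

\begin{prop}\label{prop:geo}
If $f$ is non-integrable, there are $K,\alpha,n_0$ such that the chain of every $g$ in a $C^3$ neighbourhood of $f$ is $(K,\alpha,n_0)$-transversal.
\end{prop}

\begin{prop}\label{prop:gap}
Given a rigid $(K,\alpha,n_0)$-transversal chain, there are $\eps,\kappa,C>0$ such that every $(K,\alpha,n_0)$-transversal chain $\eps$-close to it satisfies
\[
\osc(Q^nu)\le Ce^{-\kappa n}\norm u_{C^\alpha}\qquad\text{for all }u\in C^\alpha(X\times\T),\ n\ge0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
For $\phi\in C^1(M)$ put $\bar\phi(z)=m_z(\phi)$. After decreasing $\alpha$, we have $\norm{\bar\phi}_{C^\alpha}\le C\norm\phi_{C^1}$. By \eqref{eq:push}, $Q^n\bar\phi(z)=m_z(\phi\circ g^n)$. The intervals $[\min Q^n\bar\phi,\max Q^n\bar\phi]$ are nested, and by Propositions \ref{prop:geo} and \ref{prop:gap} they shrink exponentially to a point $\mu_g(\phi)$. This defines an invariant probability measure $\mu_g$.

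Let $\psi$ be $\alpha$-H\"older on $W(z)$. Cut $W(z)$ into the preimages of the arcs $W(T_wz)$ with $|w|=\lfloor n/2\rfloor$, and replace $\psi$ by its mean on each piece. With a smaller $\kappa$, this gives
\begin{equation}\label{eq:plaque}
|m_z(\psi\cdot\phi\circ g^n)-m_z(\psi)\mu_g(\phi)|\le Ce^{-\kappa n}\norm\psi_{C^\alpha}\norm\phi_{C^1}.
\end{equation}
By \eqref{eq:push} and compactness, $\mu_g$ is an average of measures $m_z$. By absolute continuity of the strong unstable foliation (see \cite[Chapter 11]{BDV}), $\Leb$ is an average of probability measures $\psi_zm_z$ with $\psi_z$ uniformly H\"older. In case (E) this is applied to the foliation $\{W(x^a,y)\}_{y\in\T}$ of the strip over the symbol $a$; the usual proof only involves the backward iterates along $x^a$. So \eqref{eq:plaque} implies \eqref{eq:mix}.

If $\mu_g(\phi)=0$, then \eqref{eq:push} and \eqref{eq:plaque} give $|m_z(\phi\circ g^i\cdot\phi\circ g^j)|\le C_\phi e^{-\kappa|i-j|}$. The $n$-th Birkhoff average of $\phi$ thus has second moment $O(1/n)$. It tends to $0$ almost surely along the squares, and then along all $n$ because $\phi$ is bounded. So the basin of $\mu_g$ has full measure for every $m_z$. Hence it has full measure for $\Leb$ and for every u-Gibbs state, which proves the uniqueness statements.

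For the support we argue as in \cite{TZ2}. If $\phi\ge0$ is not identically zero, then $\Leb(\phi\circ g^n)\ge e^{-\eps n}\Leb(\phi)$. When $\eps<\kappa$, this and \eqref{eq:mix} exclude $\mu_g(\phi)=0$.
\end{proof}

We record two identities which are used in the proofs of both propositions. Consider a chain satisfying (C1), (C2) and $|\log G'_x|\le\eps$. Fix $z=(x,y)$ and $n$ with $K\theta^n\le\frac1{10}$. For $x'\in[x]_n$ define the small real number
\[
Y(w,x')=H^w_{x',x}(y)-y .
\]
Then $Y(w,x)=0$. By (C2), $Y(w,x')$ does not change if we append to $w$ the chosen successor of its last symbol, and it vanishes if $w$ is a prefix of $w^{x_0}$. From $H^w_{x_1,x}=H^w_{x_2,x}\circ H^w_{x_1,x_2}$ we get, for pasts $x_1,x_2\in[x]_n$,
\begin{equation}\label{eq:id1}
\tfrac9{10}|H^w_{x_1,x_2}(y)-y|\le|Y(w,x_1)-Y(w,x_2)|\le\tfrac{11}{10}|H^w_{x_1,x_2}(y)-y| .
\end{equation}
From $H^{vw}_{x',x}=(G_x^v)^{-1}\circ H^w_{x'v,xv}\circ G^v_{x'}$ we get
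\begin{equation}\label{eq:id2}
|Y(vw,x')-Y(v,x')|=c\,|(H^w_{x'v,xv}-\id)(G^v_{x'}y)|,\qquad |\log c|\le\eps|v| .
\end{equation}

\subsection{Small quadrilaterals}\label{sub:quad}

For a word $v$ and $i\ge0$, let $\Delta(v,i)$ be the supremum of the \emph{rectangular increments}
\[
|Y(w,x_1)-Y(w,x_2)-Y(w',x_1)+Y(w',x_2)|
\]
over words $w,w'$ beginning with $v$ and pasts $x_1,x_2\in[x]_{n+i}$.

\begin{lemma}\label{lem:model}
Let $f$ be non-integrable. There are $c_0>0$ and a sequence $\epsilon_j\downarrow0$, depending only on $f$, with the following property. Given $\zeta>0$, if $g$ is close enough to $f$ and $n$ is large enough, then for each $z$ there is $\Omega\ge\Lambda^{-3n}$ such that
\[
\Delta(\emptyset,1)\ge(c_0-\zeta)\Omega,\qquad\Delta(v,i)\le(\epsilon_{\max(i,|v|)}+\zeta)\Omega\quad\text{for all }v,i .
\]
The threshold for $n$ is uniform in $g$ and $z$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:geo}]
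By \eqref{eq:id1} and $Y(\emptyset,\cdot)=0$,
\[
\tfrac13\Delta(\emptyset,i)\le\omega_{n+i}(z)\le2\Delta(\emptyset,i).
\]
Let $|v|=j$. By \eqref{eq:id1} at the point $T_vz$, the number $\omega_{n+j}(T_vz)$ is at most three times the supremum of $|(H^w_{x'v,xv}-\id)(G^v_xy)|$ over $w$ and $x'\in[x]_n$. Since $|G_x^vy-G_{x'}^vy|\le e^{\eps j}\omega_n(z)$, (C1) and \eqref{eq:id2} give
\[
\omega_{n+j}(T_vz)\le3e^{\eps j}\big(\Delta(v,0)+K\theta^n\omega_n(z)\big).
\]
Take $\zeta=c_0/200$, and $j_0$ with $\epsilon_{j_0}\le\zeta$. For $g$ close to $f$ and $n$ large we obtain
\[
c_0\Omega/4\le\omega_{n+1}(z)\le\omega_n(z)\le C\Omega .
\]
Moreover $\omega_{n+j}(z)$ and $\omega_{n+j}(T_vz)$ are at most $C\omega_n(z)$ for $j\le j_0$, and at most $\omega_n(z)/2$ for $j=j_0$. Iterating, we get (C3) after increasing $K$ and decreasing $\alpha$.
\end{proof}

We now set up the proof of Lemma \ref{lem:model}. Let $a=x_0$. Let $m=\lfloor n/2\rfloor$ in case (D), and $m=n$ in case (E). Given $w$ and $x'\in[x]_n$, let $p,q_1,q_2,q_3,q_4$ be the $m$-th preimages, along the coded backward orbits, of the five points
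\[
\Phi_{(x,w^a)}(y),\quad\Phi_{(x,w)}(y),\quad\Phi_{(x',w^a)}(y),\quad\Phi_{(x',w)}(H^w_{x,x'}y),\quad\Phi_{(x',w)}(y).
\]
The pairs $(p,q_1)$ and $(q_2,q_4)$ are joined by short strong unstable arcs. The pairs $(p,q_2)$ and $(q_1,q_3)$ are joined by short strong stable arcs; in case (E), $q_2=p$ and $q_3=q_1$. The points $q_3,q_4$ lie on one center leaf, exponentially close to each other.

Let $D\geq e^{-\eps m}$ be the derivative of $g^m$ along the center leaf at $p$. It does not depend on $w,x'$. Since $g^m$ commutes with holonomies, its center derivative at $q_3$ is $(1+O(\eps))D$. Its distortion between $q_3$ and $q_4$ is $1+O(me^{\eps m}|q_3-q_4|)$. Therefore
\begin{equation}\label{eq:transport}
Y(w,x')=(1+O(\eps)+o(1))\,D\,\big(y(q_4)-y(q_3)\big),
\end{equation}
where $y(q)$ is the last coordinate of $q$, and $o(1)\to0$ uniformly as $n\to\infty$.

As $w$ ranges over all futures, the $u$-coordinate $u(w)$ of $q_1-p$ fills an interval $I\ni0$. By bounded distortion, the futures beginning with $v$ fill a subinterval of relative length at most $C\Lambda^{-|v|/2}$.

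\begin{proof}[Proof of Lemma \ref{lem:model} in case {\rm(E)}]
For a backward orbit $\mathbf b=(b_0,b_1,\dots)$ of $A$, the unstable slope of $f$ is $\Theta(\mathbf b)=\sum_{k\ge1}\ell^{-k}\varphi'(b_k)$. Let $\chi(b)$ be the oscillation of $\Theta$ over the backward orbits with $b_0=b$. The function $\chi$ is continuous, and $\chi(\ell b)\ge\chi(b)/\ell$.

We claim that $\chi>0$; compare \cite[Proposition 2]{Zh}. If $\chi$ vanishes at a point, it vanishes on the dense set of its preimages, hence everywhere. Then $\Theta$ is a continuous function on $\T$ with $\ell\,\Theta(\ell b)=\Theta(b)+\varphi'(b)$. This equation shows that $\Theta$ has mean zero. A primitive of $\Theta$ then makes $\varphi$ cohomologous to a constant, a contradiction.

The arcs $g^{-n}W(x',y)$, $x'\in[x]_n$, all pass through $p$. Their slopes at $p$ are $\Theta(\mathbf b(x'))+O(\eps)$, where $\mathbf b(x')$ is the backward orbit of $\Pi(p)$ coded by $(x'_i)_{i<-n}$. Since center leaves are $\eps$-close to vertical, \eqref{eq:transport} gives
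\[
Y(w,x')=D|I|\Big(\frac{u(w)}{|I|}\big(\Theta(\mathbf b(x'))-\Theta(\mathbf b(x))\big)+O(\eps)+o(1)\Big).
\]
The oscillation of $\Theta(\mathbf b(\cdot))$ is at least $\ell^{-1}\min\chi$ on $[x]_{n+1}$, and at most $C\ell^{-i}$ on $[x]_{n+i}$. The lemma follows with $\Omega=D|I|$.
\end{proof}

\subsection{Templates}

For the rest of this section we are in case (D). The strong stable direction of $f$ is spanned by $\partial_s+\Theta(b)\partial_y$, where now
\[
\Theta=-\sum_{k\ge0}\lambda'^k(\partial_s\varphi)\circ A^k,\qquad\lambda'\,\Theta\circ A=\Theta+\partial_s\varphi .
\]
For $b\in B$ and $0<|\rho|\le1$, let $\Psi_{b,\rho}\in C^0[0,1]$ be the function $t\mapsto\rho^{-1}\Theta(b+\rho te_u)$ minus the affine function with the same values at $0$ and $1$. Let $\cT$ be the closure of the set of all $\Psi_{b,\rho}$.

\begin{lemma}\label{lem:T}
The set $\cT$ is compact. If $f$ is non-integrable, no element of $\cT$ is affine on a non-trivial interval.
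\end{lemma}

\begin{proof}
Take $k\ge0$ with $1\le|\rho|\Lambda^k<\Lambda$, and split the series for $\Theta$ at the index $k$. We get
\[
\Psi_{b,\rho}(t)=c\,\Theta(b'+c'te_u)+R(t),\qquad |c|,|c'|\in[\Lambda^{-1},\Lambda],
\]
where $|R''|\le C|\rho|\sum_{i<k}\Lambda^i\le C$, and $R(0),R(1)$ are bounded. So $\cT$ is compact, and all its elements have this form with $R\in C^{1,1}$.

Suppose that one of them is affine on an interval. Then $\Theta$ is $C^{1,1}$ along some unstable segment $J$. By the functional equation, the bounds $M_k$ for $\partial_u^2\Theta$ along $A^kJ$ satisfy $M_{k+1}\le(M_k+C)/\Lambda$, so they stay bounded. The segments $A^kJ$ become long and dense. By continuity,
\[
|\Theta(b+te_u)-2\Theta(b)+\Theta(b-te_u)|\le Ct^2\qquad\text{for all }b\in B,\ |t|\le1 .
\]
Hence $\partial_u\Theta$ exists, and it is continuous as a uniform limit of difference quotients. It satisfies
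\[
\partial_u\partial_s\varphi=(\det A)\,(\partial_u\Theta)\circ A-\partial_u\Theta .
\]
Let $k_0\in\Z^2\setminus\{0\}$ and $k_j=(A^{T})^jk_0$. Take the Fourier coefficients of this identity at $k_j$, multiply by $(\det A)^j$, and sum over $j\in\Z$. The right side telescopes to $0$ by the Riemann--Lebesgue lemma. On the left, $(\det A)^j(k_j\cdot e_u)(k_j\cdot e_s)$ is a non-zero number independent of $j$. So $\sum_j\hat\varphi(k_j)=0$.

The Fourier series of $\varphi$ converges absolutely, and the Fourier coefficients of an $A$-invariant measure are constant along the orbits of $A^T$. Hence $\varphi$ has the same integral for all invariant probability measures. By Liv\v sic's theorem \cite{Li}, a H\"older function with the same average on all periodic orbits is cohomologous to a constant. This is a contradiction.
\end{proof}

We return to $g$. Let $e^u$ be the vector field spanning $E^u$ with $u$-component $1$, and $e^s$ the one spanning $E^s$ with $s$-component $1$. Let $e^*_p$ be the linear form which vanishes on $e^u(p),e^s(p)$ and equals $1$ on $\partial_y$. Then
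\[
Dg\,e^u=\lambda_u\,e^u\circ g,\qquad Dg\,e^s=\lambda_s\,e^s\circ g,\qquad e^*_{gp}\circ Dg(p)=\lambda_c(p)\,e^*_p ,
\]
where $\lambda_u,\lambda_s,\lambda_c$ are $\eps$-close to $\lambda,\lambda',1$. Let $U_p(u)$ and $S_p(s)$ be the strong leaves through $p$, parametrised so that $U_p(0)=S_p(0)=p$, $U_p'=e^u\circ U_p$ and $S_p'=e^s\circ S_p$. Following \cite{Ts1}, consider the templates
\[
\tau_p(u)=e^*_p\big(e^s(U_p(u))\big),\qquad\tilde\tau_p(s)=e^*_p\big(e^u(S_p(s))\big).
\]
They are uniformly $(1-\eta)$-H\"older and vanish at $0$. The next lemma says that at every small scale the templates of $g$ look like those of $f$.

\begin{lemma}\label{lem:template}
Given $\zeta>0$, the following holds for all $g$ close enough to $f$, all $p\in M$, and all intervals $I=[u_0,u_0+|I|]\ni0$ shorter than a uniform constant. There are $\Psi\in\cT$, an affine function $L$, and a number $a$ with $|a|\ge|I|^{1+\eta}$, such that
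\[
|\tau_p(u_0+|I|t)-L(t)-a\Psi(t)|\le\zeta|a|\qquad\text{for }0\le t\le1 .
\]
\end{lemma}

\begin{proof}
Let $q=U_p(u)$, and define $u_k$ by $g^kq=U_{g^kp}(u_k)$ for $k\geq1$. Since $g$ is bounded in $C^3$,
\[
Dg(q)=Dg(p)+u\,D^2g(p)(e^u(p),\cdot)+O(u^2).
\]
Apply $e^*_{gp}$ to the identity $Dg(q)e^s(q)=\lambda_s(q)e^s(gq)$. As $e^s$, $\lambda_s$ and $\tau_{gp}$ are $(1-\eta)$-H\"older, we obtain
\begin{equation}\label{eq:rec}
\tau_p(u)=\frac{\lambda_s(p)}{\lambda_c(p)}\,\tau_{gp}(u_1)+c(p)u+O(|u|^{3/2}),
\end{equation}
with $c$ bounded.

Put $l_k=\prod_{i<k}\lambda_u(g^ip)$ and $r_k=\prod_{i<k}(\lambda_s/\lambda_c)(g^ip)$. Fix a small $\rho>0$, and let $N$ be the first integer with $|l_N||I|\ge\rho$. By bounded distortion, $u_k=l_ku+O(|l_ku|^2)$ for $u\in I$ and $k\le N$. Iterating \eqref{eq:rec}, we find a number $c$ such that for $u\in I$,
\[
\tau_p(u)=r_N\,\tau_{g^Np}(l_Nu)+cu+O\Big(\sum_{k\le N}|r_k|\,(|l_k||I|)^{3/2}\Big).
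\]
Consecutive terms of the sum have ratio $\Lambda^{1/2}e^{O(\eps)}$. So the error is $O(|r_N|\rho^{3/2})$.

The template of $f$ at $(b,y)$ is $\Theta(b+ue_u)-\Theta(b)$. If $g$ is close enough to $f$, in terms of $\rho$, the template of $g$ differs from it by at most $\rho^{3/2}$ on $[-1,1]$. Put $\rho'=l_N|I|$, so that $\rho\le|\rho'|\le2\Lambda\rho$. We get the required formula with $a=r_N\rho'$, with $\Psi=\Psi_{b',\rho'}$ for some $b'$, and with error at most $C\rho^{1/2}|a|$. Choose $\rho$ so that $C\rho^{1/2}\le\zeta$.

Finally $|r_Nl_N|\ge e^{-C\eps N}$ because $|\lambda\lambda'|=1$, and $N\le C\log(1/|I|)$. Hence $|a|\ge|I|^{1+\eta}$.
\end{proof}

The inverse of $f$ is a non-integrable circle extension of $A^{-1}$. Applying Lemmas \ref{lem:T} and \ref{lem:template} to $f^{-1}$ and $g^{-1}$, we get the same statements for $\tilde\tau_p$, with a compact family $\tilde\cT$.

\begin{proof}[Proof of Lemma \ref{lem:model} in case {\rm(D)}]
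With the notation of Subsection \ref{sub:quad}, write
\[
q_1=U_p(u),\qquad q_2=S_p(s),\qquad q_3=S_{q_1}(s'),\qquad q_4=U_{q_2}(u').
\]
Here $u=u(w)$ fills $I$, and $s=s(x')$ fills an interval $\tilde I\ni0$. By bounded distortion, $[x]_{n+i}$ corresponds to a subinterval of $\tilde I$ of relative length at most $C\Lambda^{-i/2}$. For $i=1$ this relative length is at least a constant $c_1>0$. Put $\delta=\Lambda^{-n/2}$. For large $n$, the lengths $|I|,|\tilde I|$ are at least $\delta^{1+\eta}$, and all four sides of the quadrilateral have length at most $d=\delta^{1-\eta}$.

Let $|q-p|\le d$, and put $R=S_q-S_p$. Since $|R'|\le C|R|^{1-\eta}$, we have $|R|\le2d$ and $|R'|\le Cd^{1-\eta}$ on $[-d^{1/2},d^{1/2}]$. As $R'''$ is bounded, interpolation gives $|R''|\le Cd^{1/2-\eta}$ on this interval. So for $|t|\le d$,
\[
S_q(t)=S_p(t)+q-p+t\,(e^s(q)-e^s(p))+O(\delta^{2.4}).
\]
The same holds for unstable leaves. Hence
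\begin{align*}
q_3-q_4={}&[S_p(s')-S_p(s)]-[U_p(u')-U_p(u)]\\
&+s'(e^s(q_1)-e^s(p))-u'(e^u(q_2)-e^u(p))+O(\delta^{2.4}).
\end{align*}
The second line is $O(d^{2-\eta})$. The vector $q_3-q_4$ and the two brackets have uniformly independent directions, so $s'-s$ and $u'-u$ are $O(d^{2-\eta})$. Now apply $e_p^*$. It is $O(d)$ on $S_p'$ and $U_p'$, so the brackets contribute $O(d^{3-\eta})$. We get
\begin{equation}\label{eq:quad}
e^*_p(q_3-q_4)=s\,\tau_p(u)-u\,\tilde\tau_p(s)+O(\delta^{2.4}).
\end{equation}
The left side equals $(1+O(\eps))(y(q_3)-y(q_4))$.

Rescale $I\times\tilde I$ to $[0,1]^2$, with coordinates $(t,\tilde t)$. Apply Lemma \ref{lem:template} to $\tau_p$ and to $\tilde\tau_p$. Up to a function of $t$ alone and a function of $\tilde t$ alone, $s\tau_p(u)-u\tilde\tau_p(s)$ is equal to $\Omega_0\,(Z(t,\tilde t)+O(\zeta))$, where $\Omega_0\ge|I|^{1+\eta}|\tilde I|\ge\delta^{2.1}$ and
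\[
Z(t,\tilde t)=a_0\,t\tilde t+a_1\,\tilde t\,\Psi(t)+a_2\,t\,\tilde\Psi(\tilde t),\qquad\sum|a_i|=1,\quad\Psi\in\cT,\quad\tilde\Psi\in\tilde\cT .
\]
The function $s\tau_p(u)-u\tilde\tau_p(s)$ vanishes when $us=0$. Its values are therefore rectangular increments, and so are $O(\Omega_0)$. Put $\Omega=D\Omega_0\ge\Lambda^{-3n}$. By \eqref{eq:transport} and \eqref{eq:quad}, the rectangular increments of $Y/\Omega$ and of $Z$ differ by $O(\zeta+\eps)+o(1)$.

The functions $Z$ form a compact subset of $C^0([0,1]^2)$ which depends only on $f$. Equicontinuity gives the sequence $\epsilon_j$. Suppose that all rectangular increments of some $Z$ vanish on $[0,1]\times J$, where $J$ is a non-trivial interval. Then $a_1\Psi$ is affine, and $a_2\tilde\Psi$ is affine on $J$. By Lemma \ref{lem:T}, $a_1=a_2=0$. Then $a_0=0$, which is impossible. By compactness, the largest rectangular increment of $Z$ on $[0,1]\times J$ is at least some $c_0>0$, for all $Z$ and all $|J|\ge c_1$. Since $\zeta$ was arbitrary, the lemma follows.
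\end{proof}

\section{Spectral gap in an anisotropic Sobolev space}\label{sec:gap}

In this section we prove Proposition \ref{prop:gap}. The manifold plays no role, and $u,v$ denote functions on $X\times\T$. We increase $n_0$ so that $K\theta^{n_0}\le\frac1{10}$, and we assume $e^\eps\le\theta^{-1/2}$. By (C1), $\omega_n\le K\theta^n$, and $\omega_n(x,\cdot)$ is $K\theta^n$-Lipschitz. Also $\omega_n(x,y)$ depends on $x$ only through $[x]_n$.

We will study $Q^N$ for a large $N$, with $\eps N\le1$. Constants $C,c$ do not depend on $N$, $\eps$ or the chain; constants $C_N$ may depend on $N$.

For each symbol $a$, choose at random a word of length $N$ following $a$, with the law given by $P$. At a point $x$, we write $w$ for the word attached to $x_0$. Let $w'$ be an independent copy of $w$, and let $\EV$ denote the expectation.

\subsection{Anisotropic Sobolev spaces}

Fix $\beta>0$ with $K^\beta<2^{\alpha^2}$. In particular $\beta<\alpha^2\leq\frac14$ and $K^\beta\theta<1$. Let $\norm\cdot$ be the norm of $L^2(\nu\times dy)$. Let $\nu_n$ be the law of $(x,x')$ when $x$ has law $\nu$, and $x'$ has law $\nu$ conditioned on $[x]_n$. This law is symmetric. By the Markov property, $(xw,x'w)$ then has law $\nu_{n+N}$. Define
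\begin{align*}
\cC(u)^2&=\iiint\frac{|u(x,y)-u(x,y')|^2}{|y-y'|^{1+2\beta}}\,dy\,dy'\,d\nu(x),\\
\cS(u)^2&=\sum_{n\ge n_0}\iint\frac{|u(x,y)-u(x',y)|^2}{\omega_n(x,y)^{2\beta}}\,dy\,d\nu_n(x,x').
\end{align*}
By Parseval's identity, $\cC(u)^2$ is comparable to $\int\sum_k|k|^{2\beta}|\hat u(x,k)|^2d\nu$. Since $\omega_n\ge K^{-n}$, both seminorms are finite on $C^{\alpha^2}(X\times\T)$. For the same reason, for $q$ in this space and $\mathcal N\in\{\cC,\cS\}$,
\begin{equation}\label{eq:mult}
\mathcal N(qu)\le\norm q_{C^0}\,\mathcal N(u)+C\norm q_{C^{\alpha^2}}\norm u .
\end{equation}

We first show that the supremum defining $\omega_n$ is attained, up to a constant, with definite probability.

\begin{lemma}\label{lem:NI}
There are $c,N_0>0$ such that for $N\ge N_0$, $n\ge n_0$ and all $(x,y)$,
\[
\frac1{\nu([x]_n)}\int_{[x]_n}\EV\,|H^w_{x',x}(y)-H^{w'}_{x',x}(y)|^2\,d\nu(x')\ge c\,\omega_n(x,y)^2 .
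\]
\end{lemma}

\begin{proof}
Put $\omega=\omega_n(x,y)$. By \eqref{eq:id1} there are a word $\bar w$ and $\bar x\in[x]_n$ with $|Y(\bar w,\bar x)|\ge\frac25\omega$. Fix $j$ with $K\theta^{j/2}\le\frac1{50}$. By (C2) we may assume $|\bar w|\ge j$.

Let $N\ge j$. Consider the event that $x'\in[\bar x]_{n+j}$, that $w$ has the same first $j$ symbols as $\bar w$, and that $w'$ has the same first $j$ symbols as $w^{x_0}$. Its probability is bounded below in terms of $j$ and $P$. On this event, \eqref{eq:id1}, \eqref{eq:id2} and (C3) show that each of
\[
|Y(w,x')-Y(w,\bar x)|,\qquad|Y(w,\bar x)-Y(\bar w,\bar x)|,\qquad|Y(w',x')|
\]
is at most $2K\theta^{j/2}\omega$. So $|Y(w,x')-Y(w',x')|\ge\omega/4$.
\end{proof}

\subsection{Lasota--Yorke inequality}

Let $N\ge N_0$, and let $u\in L^2$ have finite seminorms. Put $v_w=u\circ T_w$ and $\bar v=\EV v_w$. Changing variables, we get
\begin{equation}\label{eq:cv}
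\EV\norm{v_w}^2\le e^{\eps N}\norm u^2,\qquad\EV\,\cC(v_w)^2\le e^{4\eps N}\cC(u)^2 .
\end{equation}
Write $H=H^w_{x',x}$, and define
\begin{align*}
\mathcal V&=\EV\,\cC(v_w-\bar v)^2=\EV\,\cC(v_w)^2-\cC(\bar v)^2,\\
\mathcal R&=\EV\sum_{n\ge n_0}\iint\omega_n(x,y)^{-2\beta}\,|v_w(x,Hy)-v_w(x',y)|^2\,dy\,d\nu_n .
\end{align*}
The difference appearing in $\mathcal R$ is $u(xw,\bar y)-u(x'w,\bar y)$, where $\bar y=G^w_{x'}y$. The last inequality of (C3), at the point $(x',y)$, therefore gives
\begin{equation}\label{eq:R}
\mathcal R\le C\theta^{2\beta N}\cS(u)^2 .
\end{equation}

\begin{lemma}\label{lem:S}
We have $\cS(\bar v)^2\le\EV\,\cS(v_w)^2\le2\mathcal R+C\,\cC(u)^2$.
\end{lemma}

\begin{proof}
The first inequality is Jensen's. For the second we must estimate $v_w(x,Hy)-v_w(x,y)$. Fix $x$ and $w$. Write $v=v_w(x,\cdot)$ and $\omega_n=\omega_n(x,\cdot)$, and put
\[
F_n(y)=\omega_n(y)^{-1-2\beta}\int_{|t-y|\le4\omega_n(y)}|v(t)-v(y)|^2\,dt .
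\]
For $x'\in[x]_n$ we have $|Hy-y|\le\omega_n(y)$, so $\omega_n(Hy)/\omega_n(y)\in[\frac12,2]$. Compare both $v(Hy)$ and $v(y)$ with $v(t)$, and average over $|t-y|\le\omega_n(y)$. This gives
\[
\omega_n(y)^{-2\beta}|v(Hy)-v(y)|^2\le C\big(F_n(y)+F_n(Hy)\big).
\]
The integral of the right side in $y$ is at most $C\int F_n$. By the third inequality of (C3), the sum of $\omega_n(y)^{-1-2\beta}$ over those $n$ with $4\omega_n(y)\ge|t-y|$ is at most $C|t-y|^{-1-2\beta}$. So $\sum_n\iint F_n\,dy\,d\nu\le C\,\cC(v_w)^2$, and we conclude by \eqref{eq:cv}.
\end{proof}

The next lemma is the main estimate. It says that averaging over $w$ cannot preserve the high frequencies in $y$.

\begin{lemma}\label{lem:C}
We have $\cC(\bar v)^2\le C(\mathcal V+\mathcal R+\norm u^2)$.
\end{lemma}

\begin{proof}
Fix a real $\psi\in C_c^\infty(-1,1)$, not identically zero, with $\int\psi=0$. For $h>0$ put
\[
W_hv(y)=\int\psi(t)\,v(y-ht)\,dt,
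\]
acting in the variable $y$. Let $d\varsigma=h^{-1-2\beta}dy\,dh$ on $\T\times(0,\infty)$. The operator $(h\partial_y)^iW_h$ has the same form as $W_h$, with $\psi^{(i)}$ in place of $\psi$. So Parseval's identity gives
\begin{equation}\label{eq:wav}
c\,\cC(v)^2\le\iint|(h\partial_y)^iW_hv|^2\,d\varsigma\,d\nu\le C\,\cC(v)^2,\qquad i=0,1,2 .
\end{equation}

Let $\gamma\in(0,1)$ be small. Take $n_1\ge n_0$ with $K\theta^{n_1}\le\gamma/(4K)$. For $n\ge n_1$ put
\[
E_n(x)=\{(y,h):\gamma h/K\le\omega_n(x,y)\le\gamma h\}.
\]
By (C3), these sets cover $\T\times(0,K^{-n_1}]$, and their overlap is bounded independently of $\gamma$. By the choice of $n_1$,
\begin{equation}\label{eq:slow}
\tfrac12\le\omega_n(x,t)/\omega_n(x,y)\le2\qquad\text{if }(y,h)\in E_n(x),\ |t-y|\le h .
\end{equation}

\emph{Step 1.} Let $(y,h)\in E_n(x)$ and $x'\in[x]_n$. Put $V=W_h\bar v(x,\cdot)$, $y_1=H^w_{x',x}(y)$ and $y_2=H^{w'}_{x',x}(y)$. Both points are within $\gamma h$ of $y$, so
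\[
|y_1-y_2|\,|V'(y)|\le|V(y_1)-V(y_2)|+2\gamma h\int_{|t-y|\le\gamma h}|V''(t)|\,dt .
\]
Square this and average over $x',w,w'$. By Lemma \ref{lem:NI}, the left side becomes at least $c\gamma^2|hV'(y)|^2$. The square of the last term is at most $16\gamma^4$ times the mean of $|h^2V''|^2$ on $[y-\gamma h,y+\gamma h]$. In the remaining term we compare both $V(y_1)$ and $V(y_2)$ with $W_h\bar v(x',y)$.

Now integrate over $E_n(x)$, sum over $n\geq n_1$, and integrate over $x$. The scales $h>K^{-n_1}$ contribute at most $C_\gamma\norm u^2$ to the integral in \eqref{eq:wav} for $\bar v$. We obtain
\[
c\gamma^2\,\cC(\bar v)^2\le C\,\mathcal I+C\gamma^4\,\cC(\bar v)^2+C_\gamma\norm u^2 ,
\]
where $c,C$ do not depend on $\gamma$, and
\[
\mathcal I=\EV\sum_{n\ge n_1}\int\!\!\int_{E_n(x)}|W_h\bar v(x,Hy)-W_h\bar v(x',y)|^2\,d\varsigma\,d\nu_n(x,x').
\]
Fix $\gamma$ so small that the middle term is absorbed on the left. From now on constants may depend on $\gamma$. It remains to show that $\mathcal I\le C(\mathcal V+\mathcal R+\norm u^2)$.

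\emph{Step 2.} Write $v=v_w(x,\cdot)$. The difference appearing in $\mathcal I$ is the sum of
\begin{align*}
I_1&=W_h(\bar v-v_w)(x,Hy), & I_2&=(W_hv)(Hy)-W_h(v\circ H)(y),\\
I_3&=W_h\big(v\circ H-v_w(x',\cdot)\big)(y), & I_4&=W_h(v_w-\bar v)(x',y).
\end{align*}
By bounded overlap and \eqref{eq:wav}, $I_4$ contributes at most $C\mathcal V$. The same holds for $I_1$, after the change of variable $t=Hy$. Indeed, by \eqref{eq:slow} the point $(t,h)$ lies in the set $\{\gamma h/(2K)\le\omega_n(x,t)\le2\gamma h\}$, and these sets also have bounded overlap.

Next, $|I_3|^2$ is at most $C$ times the mean of $|v(Ht)-v_w(x',t)|^2$ over $|t-y|\le h$. By \eqref{eq:slow}, $h$ is comparable to $\omega_n(x,t)$ for such $t$. Integrating first in $(y,h)$, we see that $I_3$ contributes at most $C\mathcal R$.

Finally, working with lifts to $\R$,
\[
I_2=\int\frac1h\Big[\psi\Big(\frac{Hy-Ht}h\Big)H'(t)-\psi\Big(\frac{y-t}h\Big)\Big]v(Ht)\,dt .
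\]
The bracket vanishes for $|t-y|>2h$, and it is $O(\theta^n)$ by (C1). So $\int|I_2|^2dy\le C\theta^{2n}\int|v|^2dy$. On $E_n(x)$ we have $h\ge K^{-n}$. Thus $I_2$ contributes at most $C\sum_n(K^\beta\theta)^{2n}\norm u^2\le C\norm u^2$.
\end{proof}

\begin{cor}\label{cor:LY}
There are $a>0$, $N\geq1$, $\rho<1$ and $C_2>0$ such that, for all small enough $\eps$, the seminorm $[u]=(\cC(u)^2+a\,\cS(u)^2)^{1/2}$ satisfies
\[
[Q^Nu]\le\rho\,[u]+C_2\norm u .
\]
\end{cor}

\begin{proof}
By \eqref{eq:cv}, $\mathcal V\le e^{4\eps N}\cC(u)^2-\cC(\bar v)^2$. Together with \eqref{eq:R} and Lemmas \ref{lem:S} and \ref{lem:C}, this gives a constant $C_1$, independent of $N$, such that
\begin{align*}
\cC(\bar v)^2&\le\frac{C_1}{1+C_1}\big(e^{4\eps N}\cC(u)^2+\theta^{2\beta N}\cS(u)^2+\norm u^2\big),\\
\cS(\bar v)^2&\le C_1\big(\cC(u)^2+\theta^{2\beta N}\cS(u)^2\big).
\end{align*}
Choose $a$ with $\frac{C_1}{1+C_1}+aC_1<1$, and then $N\geq N_0$ with $(1+aC_1)\theta^{2\beta N}\le a/2$. For all small $\eps$ we get $[\bar v]\le\rho_0[u]+\norm u$, with a fixed $\rho_0<1$.

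We have $Q^Nu=\bar v+\EV(q_wv_w)$, where $1+q_w$ is the product of the ratios $\pi/P$ along $w$. Here $\norm{q_w}_{C^0}\le e^{\eps N}-1$, and $\norm{q_w}_{C^{\alpha^2}}\le C_N$ by (C1). By \eqref{eq:mult}, \eqref{eq:cv}, \eqref{eq:R} and Lemma \ref{lem:S},
\[
[\EV(q_wv_w)]\le C(e^{\eps N}-1)[u]+C_N\norm u .
\]
The corollary follows for small $\eps$.
\end{proof}

\subsection{Uniformity of the gap}

The last step is a compactness argument in the spirit of Keller and Liverani \cite{KL}.

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $Q_0$ be the operator of the rigid chain. It is a contraction of $L^2$. We claim that $Q_0^nu\to\int u$ in $L^2$ for every $u$. It is enough to treat $u=v(x)e^{2\pi iky}$ with $v$ H\"older. For $k=0$ this holds because $P$ is primitive.

For $k\ne0$, $Q_0$ acts on $v$ as a normalised complex Ruelle operator. By \cite[Chapter 4]{PP}, either its spectral radius on H\"older functions is less than $1$, or there are $c\in\R$ and a continuous function $\chi$ of modulus one with
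\[
e^{2\pi ik\vartheta(xa)}\chi(xa)=e^{ic}\chi(x)\qquad\text{for all }xa\in X .
\]
In the second case, for every word $w$,
\[
e^{2\pi ikY(w,x')}=\frac{\chi(x')\chi(xw)}{\chi(x)\chi(x'w)} .
\]
Append chosen successors to $w$. The left side does not change, and the right side tends to $\chi(x')/\chi(x)$. So the left side is independent of $w$, and equals $1$. Thus $kY$ is always an integer. This contradicts $0<\omega_n\le K\theta^n$ for large $n$, and proves the claim.

Put $|u|=\norm{u-\int u}$ and $\norm u_*=[u]+|u|$. Since $Q1=1$, Corollary \ref{cor:LY} holds with $|u|$ in place of $\norm u$. Suppose that $\int u=0$ and $\norm u_*\le1$. Since $\omega_n\le K\theta^n$, the function $u$ is within $C\theta^{\beta n}$ in $L^2$ of its average over the cylinders $[x]_n$. Its Fourier modes with $|k|>R$ have total norm at most $CR^{-\beta}$. So $u$ belongs to a compact set of mean zero functions in $L^2$, and this set does not depend on the chain.

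On this compact set $Q_0^n\to0$ uniformly. Also, for each fixed $n$, $Q^n\to Q^n_0$ uniformly on it as $\eps\to0$, because this convergence holds on continuous functions and the operators $Q$ are uniformly bounded on $L^2$.

Given $\zeta\in(0,1)$, choose $k_0$ such that $\norm{Q_0^{kN}u}\le\zeta$ for $k\ge k_0$. Choose $k_1>k_0$ with $\rho^{k_1-k_0}\le\zeta$. Then take $\eps$ so small that $\norm{Q^{kN}u-Q_0^{kN}u}\le\zeta$ for $k\le k_1$. Iterating Corollary \ref{cor:LY}, we get
\[
\norm{Q^{k_1N}u}_*\le\rho^{k_1}+C_2\sum_{k<k_1}\rho^{k_1-1-k}|Q^{kN}u|+2\zeta\le3\zeta+\frac{4C_2\zeta}{1-\rho}.
\]
This is at most $\frac12$ if $\zeta$ is small. Hence there are $C,\kappa_0>0$ such that $|Q^nu|\le Ce^{-\kappa_0n}\norm u_{C^\alpha}$ for all $u\in C^\alpha$, all $n$ and all small $\eps$.

It remains to pass from $L^2$ to $C^0$. Let $\norm u_{C^\alpha}\le1$, and let $z,z'$ be at distance at most $d<1$. By (C1), $T_wz$ and $T_wz'$ are at distance at most $Ce^{\eps|w|}d^\alpha$. Comparing the weights and the values of $u$, we get
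\[
|Q^nu(z)-Q^nu(z')|\le C(n+1)e^{\eps n}d^{\alpha^2}.
\]
Balls of radius $d$ have measure at least $cd^{L}$, for some $L$ depending only on $P$. So
\[
\osc(Q^nu)\le C(n+1)e^{\eps n}d^{\alpha^2}+Cd^{-L/2}e^{-\kappa_0n}.
\]
Take $d=e^{-\kappa_0n/L}$ and $\eps<\alpha^2\kappa_0/(2L)$.
\end{proof}

\section{Differentiability of SRB measures}\label{sec:diff}

For a $C^r$ family and $\phi\in C^{r-1}(M)$, put
\[
a_n(t)=\int\phi\circ g_t^n\,d\Leb .
\]
In case (E), let $\varrho_n(t,\cdot)$ be the density of $(g_t^n)_*\Leb$. The derivatives of $\phi\circ g_t^n$ in $t$ grow like powers of $\Lambda^n$. After integration, only the growth along the center remains.

\begin{prop}\label{prop:growth}
Given $r\geq 3$ and $\eta_0>0$, there is a $C^1$ neighbourhood of $f$ such that for every $C^r$ family in it and every compact interval $J\subset(-1,1)$,
\[
\norm{a_n}_{C^{r-1}(J)}\le Ce^{\eta_0n}\norm\phi_{C^{r-1}} .
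\]
In case {\rm(E)} we also have $\norm{\varrho_n}_{C^{r-1}(J\times M)}\le Ce^{\eta_0n}$. The constant $C$ depends on the family only through a bound for its $C^r$ norm on $J\times M$.
\end{prop}

\begin{proof}
We rescale the parameter so that it becomes a slowly expanding coordinate, and then use the usual estimates for the graph transform. Let $\eta\in(0,\log\Lambda)$ be small compared to $\eta_0/r$.

Work on the universal cover, with coordinates $(u,v)$, where $v=(s,y)$ in case (D) and $v=y$ in case (E). In case (D) use the norm $R|s|+|y|$ on $v$, with $R$ large. Then the $vv$-block of $Df$ has norm at most $1$. Put $\delta_n=\delta_0e^{-\eta n}$ and
\[
\hat g_n(\tau,u,v)=\big(e^\eta\tau,\ g_{\delta_n\tau}(u,v)\big),\qquad\tau\in\delta_n^{-1}J .
\]
Along an orbit of the sequence $\hat g_0,\hat g_1,\dots$, the parameter $t=\delta_n\tau$ is constant. The derivatives of $\hat g_n$ of orders $1$ to $r$ are bounded uniformly in $n$.

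Put $\xi=(\tau,u)$, and write $D\hat g_n=\left(\begin{smallmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{smallmatrix}\right)$ with respect to $(\xi,v)$. Given $\eps'>0$, we first take a small $C^1$ neighbourhood of $f$, and then take $\delta_0\leq 1$ small in terms of $\sup|\partial_tg_t|$. This ensures
\[
\norm{\mathsf a^{-1}}^{-1}\ge e^\eta-\eps',\qquad\norm{\mathsf b}\le\eps',\qquad\norm{\mathsf c}\le C_0,\qquad\norm{\mathsf d}\le1+\eps',
\]
where $C_0$ depends only on $f$. Let $L=2C_0/(e^\eta-1)$, and take $\eps'$ small in terms of $\eta$ and $L$. Then the successive images of a flat graph $\{v=v_0\}$ are graphs $\{v=V_n(\xi)\}$ over $\delta_n^{-1}J\times\R$, with $\norm{DV_n}\le L$. The induced maps $B_n$ in the variable $\xi$ satisfy $\norm{DB_n^{-1}}\le e^{-\eta/2}$.

Differentiate $k$ times the relation $(B_n,V_{n+1}\circ B_n)=\hat g_n(\,\cdot\,,V_n)$, for $2\le k\le r$. We find that $D^kV_{n+1}\circ(DB_n)^{\otimes k}$ equals $(\mathsf d-DV_{n+1}\mathsf b)D^kV_n$, plus terms which involve only derivatives of $V_n,V_{n+1}$ of lower order. By induction on $k$,
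\[
\norm{D^kV_{n+1}}\le e^{-k\eta/2}(1+\eps'+L\eps')\norm{D^kV_n}+C .
\]
So $V_n$, $B_n$ and $B_n^{-1}$ have uniformly bounded derivatives of orders $1$ to $r$. The maps $B_n^{-1}$ are uniform contractions. Hence the derivatives of $B_j^{-1}\circ\dots\circ B_{n-1}^{-1}$ of orders $1$ to $r$ are $O(e^{-\eta(n-j)/2})$.

For $j=0$, write this composition as $(\tau,u)\mapsto(e^{-\eta n}\tau,\gamma_n(\tau,u))$, and put $J_n=|\partial_u\gamma_n|$. By the chain rule, $\log J_n$ is a sum of $n$ terms whose derivatives decay geometrically. So the derivatives of $\log J_n$ of orders $1$ to $r-1$ are uniformly bounded.

Fix $\chi\in C_c^\infty(\R)$ with $\int\chi=1$. With $\tau=t/\delta_n$, a change of variable gives
\[
\int\phi(g_t^n(u,v_0))\,\chi(u-u_0)\,du=\int\phi(u,V_n(\tau,u))\,\chi(\gamma_n(\tau,u)-u_0)\,J_n(\tau,u)\,du .
\]
The $\tau$-derivatives of the last integrand, up to order $r-1$, are bounded by $C\norm\phi_{C^{r-1}}J_n$. They vanish unless $\gamma_n-u_0\in\operatorname{supp}\chi$. So their integrals are at most $C\norm\phi_{C^{r-1}}$. Each derivative in $t$ costs a factor $\delta_n^{-1}$. The average of the left side over $(u_0,v_0)\in M$ is $a_n(t)$, and the first bound follows.

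In case (E), the inverse branches of $(t,p)\mapsto(t,g_tp)$ are $e^\eta$-Lipschitz for the norm $R'|t|+R|u|+|y|$. Here we choose first $R$, then the neighbourhood, then $R'$. By induction on $k$, the $k$-th derivatives of their $n$-fold compositions are $O(e^{2k\eta n})$ for $1\le k\le r$. Now $\varrho_n$ is the sum of the Jacobians of the $\ell^n$ inverse branches of $g_t^n$. Each Jacobian is at most $\ell^{-n}e^{\eta n}$, and the $k$-th derivatives of its logarithm are $O(e^{2k\eta n})$ for $1\le k\le r-1$. So $\norm{\varrho_n}_{C^{r-1}}\le Ce^{2r\eta n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Item (1) is contained in Theorem \ref{thm:mix}. Let $\kappa$ be the rate in that theorem. Put $\iota=1-r'/(r-1)>0$ and $\eta_0=\iota\kappa/8$. Let $\cU$ be the intersection of the neighbourhoods in Theorem \ref{thm:mix} and Proposition \ref{prop:growth}.

By \eqref{eq:mix}, $a_n(t)\to\int\phi\,d\mu_{g_t}$, and $\norm{a_{n+1}-a_n}_{C^0}\le Ce^{-\kappa n}\norm\phi_{C^1}$. The interpolation inequality $\norm F_{C^{r'}}\le C\norm F_{C^0}^{\iota}\norm F_{C^{r-1}}^{1-\iota}$ gives
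\[
\norm{a_{n+1}-a_n}_{C^{r'}(J)}\le Ce^{(\eta_0-\iota\kappa)n}\norm\phi_{C^{r-1}} .
\]
So $a_n$ converges in $C^{r'}(J)$. This proves (2).

In case (E), test $\varrho_{n+1}-\varrho_n$ against a bump function of integral $1$ and radius $d$, whose $C^1$ norm is $O(d^{-3})$. By \eqref{eq:mix} and Proposition \ref{prop:growth},
\[
\norm{\varrho_{n+1}-\varrho_n}_{C^0}\le Cd\,e^{\eta_0n}+Cd^{-3}e^{-\kappa n}.
\]
Take $d=e^{-\kappa n/4}$ and interpolate. We get $\norm{\varrho_{n+1}-\varrho_n}_{C^{r'}(J\times M)}\le Ce^{(\eta_0-\iota\kappa/4)n}$, which is summable. This proves (3).
\end{proof}

Taking $r'\geq1$, we see that $a_n$ converges in $C^1$. Suppose that $g_0=f$, and put $\dot g=\partial_tg_t|_{t=0}$. Since $f$ preserves $\Leb$, computing $\lim a_n'(0)$ gives the usual response formula
\begin{equation}\label{eq:LR}
\frac d{dt}\Big|_{t=0}\int\phi\,d\mu_{g_t}=\sum_{n\ge0}\int D(\phi\circ f^n)(fp)\,\dot g(p)\,d\Leb(p).
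\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:mc}]
Every $g\in\cU$ is topologically mixing, since $\mu_g$ is mixing and has full support. A map close to $f$ is not Anosov, since its action on $H_1(\T^3)$ has the eigenvalue $1$. The only u-Gibbs state of $g$ is $\mu_g$, which depends continuously on $g$ by \eqref{eq:mix}. So the maps for which $\mu_g$ has negative center exponent form an open set. We show that this set accumulates on $f$, by a second order expansion of the exponent as in \cite{Do2}.

Fix $k_0\in\Z^2\setminus\{0\}$, and let $k=jk_0$ with $j$ a large integer. Put $\psi(b,y)=\cos2\pi(k\cdot b+y)$ and
\[
g_t(b,y)=\Big(Ab,\ y+\varphi(b)+\frac t{2\pi}\sin2\pi(k\cdot b+y)\Big).
\]
Let $c_n=\int\psi\cdot\psi\circ f^n\,d\Leb$. By \eqref{eq:LR} and an integration by parts in $y$, we have $\int\psi\,d\mu_{g_t}=-t\sum_{n\ge1}c_n+o(t)$. So the center exponent of $\mu_{g_t}$ is
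\[
\int\log(1+t\psi)\,d\mu_{g_t}=-t^2\Big(\frac14+\sum_{n\ge1}c_n\Big)+o(t^2).
\]
Now
\[
c_n=\frac12\operatorname{Re}\int e^{2\pi i\,k\cdot(A^nb-b)}\,e^{2\pi i\sum_{l<n}\varphi(A^lb)}\,db .
\]
The first factor has frequency $(\lambda^n-1)\,k\cdot e_u$ along $e_u$. The derivative of the second along $e_u$ is $O(\Lambda^n)$. One integration by parts gives $|c_n|\le C/j$. By \eqref{eq:mix} we also have $|c_n|\le Cj^2e^{-\kappa n}$. Hence $\sum_{n\geq1}|c_n|=O(j^{-1}\log j)$. For large $j$, the exponent is therefore negative for all small $t\ne0$.
\end{proof}

\section{Nondifferentiability at the critical order}\label{sec:sharp}

For $W\in C^\infty(B)$ put $g^W(b,y)=(Ab+W(b)e_u,\ y+\varphi(b))$. Fix a non-zero integer vector $k_0$. Let $k_n=(A^T)^nk_0$ and $\phi(b,y)=\cos(2\pi k_0\cdot b)$. By \eqref{eq:LR} and an integration by parts, the derivative of $t\mapsto\int\phi\,d\mu_{g^{tW}}$ at $0$ is
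\[
\cL(W)=-\frac1\lambda\sum_{n\ge1}\int\partial_uW(b)\cos(2\pi k_n\cdot b)\,db .
\]
Apply Theorem \ref{thm:diff}(2), with the exponents $3$ and $11/6$, to the families $g^{tW}$ for which $\norm W_{C^3}$ equals a small constant. Since $\int\phi\,d\Leb=0$, we find that for all $W$ small in $C^3$,
\begin{equation}\label{eq:taylor}
\Big|\int\phi\,d\mu_{g^W}-\cL(W)\Big|\le C\norm W_{C^3}^{11/6}.
\end{equation}

\begin{lemma}\label{lem:riesz}
The functional $\cL$ is unbounded for the $C^1$ norm on trigonometric polynomials.
\end{lemma}

\begin{proof}
We use a classical Riesz product. Fix a large integer $q$, and put
\[
F_N(b)=\operatorname{Im}\prod_{j=1}^N\big(1+iN^{-1/2}\cos(2\pi k_{qj}\cdot b)\big).
\]
Then $|F_N|\le e^{1/2}$. Expand the product. The term $1$ does not contribute to $F_N$. The other terms have coefficients of modulus at most $1$, and frequencies $k=\sum_{j\le l}\epsilon_jk_{qj}$ with $\epsilon_j\in\{0,\pm1\}$ and $\epsilon_l\ne0$.

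For large $q$, the ratio of $|k\cdot e_u|$ to $\Lambda^{ql}|k_0\cdot e_u|$ lies in $(\Lambda^{-1/2},\Lambda^{1/2})$. In case (D), $k\cdot e_s$ is bounded. So $F_N=\partial_uW_N$ for a trigonometric polynomial $W_N$ with
\[
\norm{W_N}_{C^1}\le C+C\sum_l3^l\Lambda^{-ql}\le C .
\]
The same estimate on $k\cdot e_u$ shows that $k=\pm k_n$ only if $n=ql$ and $\epsilon_j=0$ for all $j<l$. Hence $|\cL(W_N)|=\sqrt N/(2\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\chi$ be a smooth compactly supported function of integral $1$ on $\R^{\dim B}$. For $W\in C^1(B)$ and $t\in\R$, put $W_t(b)=\int\chi(v)W(b-tv)\,dv$. For $0<t\le1$,
\[
|\cL(W_t)|\le C\norm W_{C^1}\sum_{n\geq1}|\hat\chi(tk_n)|\le C\norm W_{C^1}\log(2/t).
\]
For trigonometric polynomials, $\cL(W_t)\to\cL(W)$ as $t\to0$. By Lemma \ref{lem:riesz} and the uniform boundedness principle, there is $W\in C^1(B)$ such that $\cL(W_t)$ is unbounded as $t\downarrow0$.

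The function $(t,b)\mapsto W_t(b)$ is $C^1$, and it is smooth for $t\ne0$. A derivative of order $k\ge2$ is $t^{1-k}$ times the integral of $DW(b-tv)$ against a fixed kernel of mean zero. So it is $o(|t|^{1-k})$ as $t\to0$. By Leibniz's rule, $t^{r-1}W_t(b)$ is $C^r$ in $(t,b)$, and $\norm{t^{r-1}W_t}_{C^3}\le C|t|^{r-3}$.

Put $g_t=g^{t^{r-1}W_t}$ for small $t$. After a linear change of parameter, this is a $C^r$ family in the given neighbourhood. For $r\ge6$ we have $\frac{11}6(r-3)\ge r-1$. So \eqref{eq:taylor} gives
\[
\int\phi\,d\mu_{g_t}=t^{r-1}\big(\cL(W_t)+O(1)\big)\qquad\text{as }t\downarrow0 .
\]
This function is $o(t^{r-2})$, but it is not $O(t^{r-1})$. By Taylor's formula it cannot be $C^{r-1}$ near $0$.
\end{proof}

\end{document}
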